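\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\TT}{{\mathbb T}^3}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Curl}{\operatorname{Curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\ns}[1]{\|#1\|_{*}}
\newcommand{\nphi}[1]{\|#1\|_{\Phi}}
\newcommand{\nm}[1]{\|#1\|_{H^{-1}}}

\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\begin{document}

\begin{center}
\textbf{ON THE AVERAGING PROBLEM FOR RELATIVISTIC DUST}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{2\baselineskip}

\section{Introduction}

\subsection{Abstract}

We consider self-gravitating matter without pressure on $[0,\bar T]\times\TT$. It is governed by the Einstein--dust system
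\begin{equation}\label{E}
\left\{\begin{array}{l}
R^{\mu\nu}-\frac12Rg^{\mu\nu}+\Lambda g^{\mu\nu}=\rho\,u^\mu u^\nu,\\[2pt]
(\rho u^\alpha)_{;\alpha}=0,\qquad u^\alpha u^\beta{}_{;\alpha}=0,\qquad g(u,u)=-1,
\end{array}\right.
\end{equation}
where $g$ is a Lorentzian metric, $\rho$ the density, $u$ the four-velocity and $\Lambda$ any real constant. In cosmology one replaces the true density by a smooth average before solving (\ref{E}). We justify this for bounded density contrasts, over times of the order of the free-fall time.

Take any smooth solution with positive density, and gather its initial mass into clumps of size $\ell$. The clumps may occur throughout space, have sharp edges and be separated by vacuum. No symmetry or periodicity is required. We prove that an exact solution with these clumps exists on a time interval which does not depend on $\ell$. It tends to the smooth solution as $\ell\to0$, with an error bounded by the $H^{-1}$ norm of the contrast.

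\subsection{Brief history of the problem}

In 1945, A.~Einstein and E.~Straus~\cite{ES} showed that the mass in a ball of a Friedmann universe can be concentrated at the centre without disturbing the exterior. This construction needs exact spherical symmetry in each ball. In 1957, R.~Lindquist and J.~Wheeler~\cite{LW} argued, by an approximate method, that a lattice of masses should expand like a Friedmann universe. The general question was put forward by G.~Ellis~\cite{Ellis} in 1984: since the equations are nonlinear, does averaging commute with the evolution? The possible discrepancy is called \emph{backreaction}.

Two formalisms dominate the discussion. T.~Buchert~\cite{Bu} derived equations for spatial averages, which contain an undetermined term. S.~Green and R.~Wald~\cite{GW1} proved that backreaction can only act as radiation, \emph{assuming} that one has a family of solutions which obeys certain uniform bounds. Their hypotheses have been disputed~\cite{B11}, and examples are scarce. To our knowledge, those available have local or global symmetries, or a source defined afterwards from the metric, or they solve the dust equations only approximately (see~\cite{GW2,CS,SG}). For universes made of many bodies there are formal expansions~\cite{BL}, and a continuum limit for initial data~\cite{Ko}.

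The closest theorems on the evolution concern the Newtonian limit. T.~Oliynyk treated periodic flows~\cite{O1}, and then a Friedmann background carrying a finite or summable collection of lumps of size $\ell$~\cite{O2}. C.~Liu and Oliynyk~\cite{LO} obtained such solutions globally to the future, for small data and $\Lambda>0$. In these works the fluid has a small positive pressure, the density is positive and has several derivatives, and the limit is homogeneous. The Cauchy theory for dust, from Y.~Four\`es-Bruhat~\cite{FB} to~\cite{CBF,HS}, also uses Sobolev norms of the density. For clumps of size $\ell$ it gives a lifespan which tends to zero with $\ell$.

The obstacle is that the tidal field is a singular integral of the density, so that it is not controlled by $\|\rho\|_{L^\infty}$. The same obstacle arises for vortex patches. There it was removed by means of tangential regularity, by J.-Y.~Chemin~\cite{Ch} in the plane and, in three dimensions, by P.~Gamblin and X.~Saint Raymond~\cite{GSR} and A.~Dutrifoy~\cite{Du}. We take from these works the division into static and dynamic estimates, and the recovery of a gradient from a divergence and a curl which are regular in tangential directions only. Three more ideas are borrowed. Differentiation along $u$, followed by an elliptic estimate, comes from~\cite{FB,HS}. The divergence form of the quadratic term in the equation for the volume was used in Newtonian cosmology by Buchert and Ehlers~\cite{BE}. The separate treatment of the scales above and below $\ell$ is usual in homogenization~\cite{AL}.

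\subsection{Notations}\label{notations}

We write $\TT=\RR^3/{\mathbb Z}^3$ and $x^0=t$. Greek indices run from 0 to 3 and Latin ones from 1 to 3. The space-time gradient in coordinates is $\partial$, the spatial gradient is $\nabla$, and $\|\cdot\|_p$ is the norm of $L^p(\TT)$. All function spaces refer to the space variables. The Littlewood--Paley blocks are $\Delta_j$, $j\ge0$, with $\Delta_0$ containing the low frequencies. A number $r\in\,]0,\frac12[$ is fixed.

We also fix a smooth solution $(\bar g,\bar\rho,\bar u)$ of (\ref{E}) on $[0,\bar T]\times\TT$, with $\bar\rho>0$, $\bar u^0>0$ and spacelike slices $\{t=\mathrm{const}\}$. It is called the \emph{background}, and bars always refer to it. It may be inhomogeneous and rotating. All constants may depend on it and on $r$.

Our unknowns will be
\[
\gamma^{\mu\nu}=\sqrt{|g|}\,g^{\mu\nu},\qquad U=(1,v)=u/u^0,\qquad m=\sqrt{|g|}\,\rho u^0,
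\]
and we set $D=\partial_t+v\cdot\nabla$. We choose space coordinates which are constant along $\bar u$. Thus $\bar v=0$, and $\bar m$ does not depend on $t$.

Let $H^\mu=\partial_\nu(\gamma^{\mu\nu}-\bar\gamma^{\mu\nu})$. By the Landau--Lifshitz formula, the left member of the Einstein equations, multiplied by $2|g|$, is
\[
\gamma^{\alpha\beta}\partial_\alpha\partial_\beta\gamma^{\mu\nu}-Q^{\mu\nu}
+\gamma^{\mu\nu}\partial_\alpha H^\alpha-\gamma^{\mu\alpha}\partial_\alpha H^\nu-\gamma^{\nu\alpha}\partial_\alpha H^\mu,
\]
where $Q$ is a smooth function of $(t,x,\gamma,\partial\gamma)$. So in the gauge $H=0$ the system (\ref{E}) becomes
\begin{equation}\label{R}
\left\{\begin{array}{l}
\gamma^{\alpha\beta}\partial_\alpha\partial_\beta\gamma=mS(\gamma,v)+Q(t,x,\gamma,\partial\gamma),\\[2pt]
Dv=V(\gamma,\partial\gamma,v),\\[2pt]
\partial_tm+\dv(mv)=0,
\end{array}\right.
\end{equation}
with $S=k\,U\otimes U$, $k=2\sqrt{|g|}\,u^0$ and $V^i=(v^i\Gamma^0_{\alpha\beta}-\Gamma^i_{\alpha\beta})U^\alpha U^\beta$. It is always understood that the slices are spacelike and that $U$ is timelike. We fix $\eta_0>0$ so that this holds whenever $|\gamma-\bar\gamma|+|v|\le\eta_0$.

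The data for (\ref{R}) are the values of $(\gamma,\partial_t\gamma,v,m)$ at $t=0$; higher time derivatives are computed from the equations. The data \emph{satisfy the constraints} if $H=\partial_tH=0$ at $t=0$. We use the following classical theorem~\cite{FB}. Smooth data give a unique maximal smooth solution of (\ref{R}). It can be continued as long as it is bounded in $C^\infty$ and $|\gamma-\bar\gamma|+|v|\le\eta_0$. If the constraints are satisfied, then $H$ vanishes identically, by the Bianchi identities, and (\ref{E}) holds.

A \emph{strong solution of size $A$} is a solution of (\ref{R}) in the sense of distributions such that $|\gamma-\bar\gamma|+|v|\le\eta_0$ and, for almost every $t$,
\[
\|\partial\gamma\|_\infty+\|\partial^2\gamma\|_6+\|\partial v\|_\infty+\|m\|_\infty\le A .
\]
The distance between two solutions at time $t$ is
\[
d(t)=\|\gamma-\gamma'\|_2+\|\partial\gamma-\partial\gamma'\|_2+\|v-v'\|_2+\nm{m-m'}.
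\]
When only one solution is mentioned, the other is the background.

For a covector field $W$ we put $\Div W=\gamma^{\alpha\beta}\partial_\alpha W_\beta$ and $\Curl W=(\partial_\alpha W_\beta-\partial_\beta W_\alpha)$. Replacing $\partial_t$ by $D-v\cdot\nabla$, one finds
\begin{equation}\label{id}
\Div W=a^{ij}\partial_iW_j+\gamma^{00}DW_0+(2\gamma^{0i}-\gamma^{00}v^i)DW_i+O(|\Curl W|),
\end{equation}
where $a^{ij}=\gamma(dx^i-v^idt,\,dx^j-v^jdt)$. The matrix $a$ is positive definite, because the covectors $dx^i-v^idt$ annihilate the timelike vector $U$. Note that $\bar a^{ij}=\bar\gamma^{ij}$.

\subsection{Results}

We first describe the admissible clumps. Inside a ball of radius $\ell$, the density may vary arbitrarily across a family of surfaces, and must be H\"older continuous along them.

\begin{definition}
Let $0<\ell\le\frac14$ and $L\ge1$. An $(\ell,L)$-striation is a family $\Phi=(\phi_x)_{x\in\TT}$ of $C^1$ functions $\phi_x:B(x,\ell)\to\RR$ such that
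\[
1\le|\nabla\phi_x|\le L,\qquad |\nabla\phi_x(y)-\nabla\phi_x(y')|\le L\,(|y-y'|/\ell)^r .
\]
With $F$ ranging over the bounded Borel functions on $\RR$, we set
\[
\nphi f=\sup_x\ \inf_F\Big\{\sup|F|+\sup_{0<R\le\ell}(\ell/R)^rR^{-3/2}\|f-F\circ\phi_x\|_{L^2(B(x,R))}\Big\}.
\]
\end{definition}

Above the scale $\ell$, we only ask that the excess of mass averages out at some power rate.

\begin{definition}\label{defcontrast}
An $(\ell,L,M)$-contrast is a function $\delta\ge-1$ on $\TT$ such that
\begin{enumerate}
\item $\nphi\delta\le M$ for some $(\ell,L)$-striation $\Phi$, and
\item the mean of $\delta$ over any coordinate cube of side $R\le1$ is at most $M(\ell/R)^r$ in absolute value.
\end{enumerate}
\end{definition}

Such a function satisfies $\|\delta\|_\infty\le M$ and $\nm\delta\le CM\ell^r$. As an example, cut $\TT$ into $n^3$ cells, and collect the mass of each cell into a body whose shape and position may change from one cell to the next (see section~\ref{appl}). Here is the main result.

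\begin{thm}\label{thm1}
For every $L$ there is $c>0$, and for every $L$ and $M>0$ there are $\ell_0>0$ and $C$, with the following property. Let $\delta$ be an $(\ell,L,M)$-contrast with $\ell\le\ell_0$, and let
\[
T=\min(\bar T,\,c/\sqrt M).
\]
Then the Einstein--dust system (\ref{E}) has a solution on $[0,T]\times\TT$ which satisfies $H=0$, is a strong solution of size $C$, and has the initial density
\[
\rho|_{t=0}=\lambda\,(1+\delta)\,\bar\rho|_{t=0},\qquad \|\lambda\|_{W^{2,6}}\le C,\quad\|\lambda-1\|_{H^1}\le C\nm\delta .
\]
Its distance to the background satisfies
\[
d(t)\le C\nm\delta,\qquad\forall t\in[0,T].
\]
\end{thm}

The factor $\lambda$ serves to solve the constraints, and it tends to 1 in $C^1$ as $\ell\to0$. The amplitude $M$ is arbitrary. When it is below a threshold independent of $\ell$, the solution lives on the whole interval $[0,\bar T]$. When it is large, $M^{-1/2}$ is the order of the free-fall time of a clump, after which shell crossings are to be expected. We make no claim about later times, or about contrasts which become unbounded as $\ell\to0$. Proposition~\ref{propmain} below covers more general smooth data, with small-scale shear and vorticity of order one.

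The error estimate comes from the next theorem, which also shows that strong solutions are determined by their data.

\begin{thm}\label{thm2}
Two strong solutions of size $A$ on $[0,T]\subset[0,\bar T]$ satisfy $d(t)\le C(A)\,d(0)$ for all $t\in[0,T]$.
\end{thm}

Finally, for bounded densities with no structure at all, averaging remains valid as long as the velocity gradient stays bounded.

\begin{thm}\label{thm3}
For every $A$ there are $\epsilon>0$ and $C$ with the following property. Consider a smooth solution of (\ref{R}) on $[0,T[\,\subset[0,\bar T]$ such that $|\nabla v|\le A$. Suppose that, at $t=0$,
\[
\|m\|_\infty+\|\partial\gamma\|_{W^{1,6}}+\|D\partial\gamma\|_{H^1}\le A,\qquad d(0)\le\epsilon .
\]
Then the solution extends smoothly to $[0,T]$, it is a strong solution of size $C$, and
\[
\|D\partial\gamma(t)\|_{H^1}\le C,\qquad d(t)\le C\,d(0),\qquad\forall t\in[0,T].
\]
\end{thm}

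The bound on $D\partial\gamma$ means that the rough part of the gravitational field travels with the matter.

\subsection{Plan of the article}

Theorem~\ref{thm1} is deduced from theorem~\ref{thm3} in section~\ref{exists}, where we solve the constraints and bound the velocity gradient. Theorems~\ref{thm2} and~\ref{thm3} are proved in section~\ref{stab}, which does not depend on section~\ref{exists}. In section~\ref{appl} we apply the results to universes made of many bodies, and draw the consequences for backreaction.

\section{Existence of the solution}\label{exists}

\subsection{Scheme of the proof}\label{scheme}

Given an $(\ell,L)$-striation $\Phi$, define
\[
|f|_\ell=\sup_{j\ge0}\frac{\|\Delta_jf\|_\infty}{2^{-jr}+(2^j\ell)^r},\qquad \ns f=\nphi f+|f|_\ell .
\]
For vectors and matrices we add the norms of the entries. No constant below depends on $\ell$, or on $\Phi$ otherwise than through $L$. Theorem~\ref{thm1} rests on two statements about smooth data.

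\begin{prop}\label{propmain}
For every $L$ there is $c>0$, and for all $L$, $M>0$ and $E$ there are $\epsilon>0$ and $C$, with the following property. Suppose that smooth data satisfy the constraints and
\begin{gather}
\ns{m-\bar m}\le M,\qquad\ns{\nabla v}\le\sqrt M,\label{hyp1}\\
\|\partial\gamma\|_{W^{1,6}}+\|D\partial\gamma\|_{H^1}\le E,\qquad d(0)\le\epsilon.\label{hyp2}
\end{gather}
Then the solution is smooth on $[0,T]$, where $T=\min(\bar T,c/\sqrt M)$, and the conclusions of theorem~\ref{thm3} hold there.
\end{prop}

\begin{prop}\label{propdata}
For every $M$ there are $\epsilon_1>0$ and $E$ with the following property. Let $\delta\ge-1$ be smooth, with $\|\delta\|_\infty\le M$ and $\|\delta\|_{W^{-1,6}}\le\epsilon_1$. Then there are smooth data satisfying the constraints, and positive functions $\lambda$ and $\lambda'$, such that $\rho=\lambda(1+\delta)\bar\rho$, $m=\lambda'(1+\delta)\bar m$ and
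\begin{gather*}
\|(\lambda,\lambda',v)\|_{W^{2,6}}+\|\partial\gamma\|_{W^{1,6}}+\|D\partial\gamma\|_{H^1}\le E,\\
\|(\lambda-1,\lambda'-1,v)\|_{H^1}+d(0)\le E\nm\delta .
\end{gather*}
\end{prop}

\begin{proof}[Proof of theorem~\ref{thm1}]
Let $\delta_\tau$ be the regularizations of $\delta$ given by lemma~\ref{lemreg} below. They satisfy
\[
\delta_\tau\ge-1,\quad\|\delta_\tau\|_\infty\le M,\quad\ns{\delta_\tau}\le CM,\quad\|\delta_\tau\|_{W^{-1,6}}\le CM\ell^r,
\]
and $\nm{\delta_\tau}\le\nm\delta$. For small $\ell$ we may apply proposition~\ref{propdata} to them. By interpolation, $\lambda'-1$ and $v$ tend to zero in $C^{1+r}$ as $\ell\to0$, uniformly in $\tau$. So by (\ref{module}) below, for $\ell\le\ell_0$, the data satisfy (\ref{hyp1}) with $C'M$ in place of $M$, where $C'$ depends only on $L$. They also satisfy (\ref{hyp2}). Proposition~\ref{propmain} gives smooth solutions of (\ref{E}) on a common interval of the required length. Their sizes are bounded, and $d(t)\le C\nm\delta$.

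Now let $\tau\to0$. Space-time has dimension $4<6$, so along a subsequence $\gamma$ converges in $C^1([0,T]\times\TT)$. We may also assume that $v$ converges uniformly, that $m$ converges in $C([0,T];H^{-1})$, and that $\lambda$ converges in $C^1$. The quantities $\partial^2\gamma$, $\partial v$ and $m$ converge weakly. They enter (\ref{R}) linearly, with coefficients which converge uniformly. Hence the limit is a strong solution with $H=0$, and it has the stated properties.
\end{proof}

To prove proposition~\ref{propmain} we follow the particles. Let $X(t,\cdot)$ be the flow of $v$, write $\hat f=f(t,X)$, and let $p_i=g_{i\alpha}u^\alpha$. We set
\[
J=\nabla X,\qquad Y=J-I,\qquad\zeta=\hat p-\bar p,\qquad\Xi=(\hat\gamma,\widehat{\partial\gamma},\hat p).
\]
The next lemma is proved in section~\ref{dynam}.

\begin{lem}\label{lemdyn}
There are $c_0\in\,]0,\frac12]$ and $C_1\ge1$, depending only on $L$, with the following property. Consider a smooth solution of (\ref{E}) whose data satisfy (\ref{hyp1}). Suppose that $\ns Y\le c_0$ and $\|\Xi-\bar\Xi\|_{C^r}\le\eta\le c_0$ on $[0,t]$. Then $h=\ns Y+\ns{\nabla\zeta}$ satisfies
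\begin{gather}
h(t)\le C_1(\sqrt M+\eta+Mt)+C_1\int_0^th(1+h)\,ds,\label{dyn1}\\
\ns{\partial_tY(t)}\le C_1(h(t)+\eta).\label{dyn2}
\end{gather}
\end{lem}

\begin{proof}[Proof of proposition~\ref{propmain}]
Put $K=3C_1e^{C_1(\bar T+1)}$, and choose $c\le1$ such that $Kc\le\frac12$ and $C_1(K+1)c\le c_0/2$. Let
\[
A=\|\bar m\|_\infty+M+E+4C_1(K+1)\sqrt M .
\]
Let $[0,T_1[$ be the largest subinterval of $[0,T[$ on which the solution exists and
\begin{equation}\label{boot}
\|\nabla v\|_\infty<A,\qquad\ns Y<c_0,\qquad\int_0^th\,ds<1 .
\end{equation}
These quantities are continuous in $t$, since $\ns f\le C\|f\|_{C^r}$. In particular $T_1>0$.

If $\epsilon$ is small, theorem~\ref{thm3} applies on $[0,T_1[$. So the solution is smooth on $[0,T_1]$, and $(\gamma,\partial\gamma,p,v)$ is bounded in $W^{1,6}\subset C^{1/2}$. The inequality
\begin{equation}\label{interp}
\|f\|_\infty\le C\|f\|_2^{1/4}\|f\|_{C^{1/2}}^{3/4}
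\end{equation}
shows that these functions are uniformly within $C\epsilon^{1/4}$ of their background values. In particular $|X(t,x)-x|\le C\epsilon^{1/4}$. As $X$ is uniformly Lipschitzian, $\Xi-\bar\Xi$ is bounded in $C^{1/2}$ and small in $L^\infty$. Since $r<\frac12$, we can fix $\epsilon$ so that lemma~\ref{lemdyn} applies with $\eta=\min(c_0,\sqrt M)$.

We have $Mt\le\sqrt M$. Hence (\ref{dyn1}), (\ref{boot}) and Gronwall's lemma give $h\le K\sqrt M$. It follows that $\int_0^th\le\frac12$. By (\ref{dyn2}) we also get $\ns Y\le c_0/2$ and
\[
\|\nabla v\|_\infty=\|(\partial_tY)J^{-1}\|_\infty\le2C_1(K+1)\sqrt M\le A/2 .
\]
So (\ref{boot}) still holds at $T_1$. By local existence, $T_1=T$.
\end{proof}

\subsection{Construction of the data}\label{data}

Here we prove proposition~\ref{propdata}. Everything takes place at $t=0$, and a dot denotes a time derivative. The difference $w=\gamma-\bar\gamma$ obeys
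\begin{equation}\label{eqw}
\gamma^{\alpha\beta}\partial_\alpha\partial_\beta w=mk\,U\otimes U-\bar\sigma\,\bar U\otimes\bar U+Q'(x,w,\partial w),
\end{equation}
where $\bar\sigma=\bar m\bar k>0$ and $Q'(x,0,0)=0$. The constraints say two things. First, $\dot w^{0\mu}=-\partial_iw^{i\mu}$. Second, the components $0\mu$ of (\ref{eqw}) hold with $\ddot w^{0\mu}$ replaced by $-\partial_i\dot w^{i\mu}$.

\subsubsection{Reduction to an elliptic system}

The unknown is $y=(\psi,z)$, where $\psi$ is a scalar and $z=(z^0,\dots,z^3)$. Let $\tilde z$ be the symmetric matrix with $\tilde z^{0\mu}=z^\mu$ and $\tilde z^{ij}=0$. For a large constant $\kappa$, define $\sigma$ and $U=(1,v)$ by
\[
\sigma U=\bar\sigma\bar U+\kappa z,
\]
and take the data
\begin{gather*}
w=\psi\,U\otimes U+\tilde z,\qquad m=\sigma(1+\delta)/k,\\
\dot w=-\partial_j(\psi v^jU\otimes U)-(\partial_jz^j)\,\bar U\otimes\bar U .
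\end{gather*}
The first constraint holds identically. Moreover $\lambda'=\sigma\bar k/(\bar\sigma k)$ and $\lambda=\lambda'\bar k/k$ are smooth functions of $(x,y)$, equal to 1 at $y=0$.

We have $-\partial_i\dot w^{i\mu}=\partial_i\partial_j(\psi v^iv^jU^\mu)$. So in the second constraint, the second derivatives of $\psi$ add up to $U^\mu a^{ij}\partial_i\partial_j\psi$. The matter terms are $\sigma\delta U^\mu+\kappa z^\mu$. It is therefore enough to solve
\begin{gather}
a^{ij}\partial_i\partial_j\psi-\psi=\sigma\delta,\label{eqpsi}\\
\gamma^{ij}\partial_i\partial_jz-2\bar U\gamma^{0i}\partial_i\partial_jz^j+\psi B(x,y)\nabla^2z-\kappa z=N(x,y,\nabla y).\label{eqz}
\end{gather}
Here $B$ comes from the second derivatives of $U$, and $N$ collects the remaining terms. Both are smooth, and $N(x,0,0)=0$. Neither $\delta$ nor $\nabla^2\psi$ occurs in (\ref{eqz}). The restriction of $N$ to $\psi=0$, $\nabla\psi=0$ does not depend on $\kappa$, because $w$ and $\partial w$ then do not.

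Write the system as
\begin{equation}\label{fix}
\mathcal Ly=(\sigma\delta,0)+B_1(x,y)\nabla^2y+B_2(x,y,\nabla y),
\end{equation}
where $\mathcal L$ is linear, $B_1(x,0)=0$ and $B_2=O(|y|^2+|\nabla y|^2)$. The operator $\mathcal L$ is elliptic and block triangular, with smooth coefficients. Its first diagonal block, $\bar\gamma^{ij}\partial_i\partial_j-1$, is invertible by the maximum principle. The second is $\mathcal P-\kappa$, where $\mathcal P$ does not depend on $\kappa$ and has the principal part $\bar\gamma^{ij}\partial_i\partial_jz-2\bar U\bar\gamma^{0i}\partial_i\partial_jz^j$. Test $\kappa z-\mathcal Pz$ against $(\epsilon_0z^0,z^1,z^2,z^3)$, with $\epsilon_0$ small. The resulting form is coercive on $H^1$ for large $\kappa$, and we fix such a $\kappa$. By elliptic regularity, $\mathcal L$ is an isomorphism from $W^{s+2,q}$ onto $W^{s,q}$ for all $s$ and all $q\in\,]1,\infty[$.

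\subsubsection{Resolution}

For $R_1\ge1$ and small $\eta_1$, let
\[
\mathcal K=\{y;\ \|y\|_{W^{2,6}}\le R_1,\ \|y\|_{C^1}\le\eta_1\}.
\]
This is a compact convex subset of $C^1$. Let $y\in\mathcal K$. The first term on the right of (\ref{fix}) is at most $CM$ in $L^6$, and at most $C\epsilon_1$ in $W^{-1,6}$. The other two are at most $C\eta_1R_1$ in $L^6$. They are at most $C\eta_1^2$ in $W^{-1,6}$, since
\[
B_1\nabla^2y=\nabla(B_1\nabla y)-\nabla[B_1(x,y)]\,\nabla y .
\]
We use the inequality $\|f\|_{C^1}^2\le C\|f\|_{W^{1,6}}\|f\|_{W^{2,6}}$. The image under $\mathcal L^{-1}$ of the right member of (\ref{fix}) is then bounded by
\[
CM+C\eta_1R_1\ \text{ in }W^{2,6},\qquad C(M\epsilon_1)^{1/2}+C\eta_1^{3/2}R_1^{1/2}\ \text{ in }C^1 .
\]
Choose $R_1=1+2CM$, then $\eta_1$ small, then $\epsilon_1$ small. We obtain a map from $\mathcal K$ into itself. It is continuous for the $C^1$ topology, because convergence in $\mathcal K$ implies weak convergence in $L^6$ of the right members. Schauder's theorem provides a solution $y\in\mathcal K$. It is smooth by elliptic regularity, since $\delta$ is smooth.

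The same decomposition gives $\|y\|_{H^1}\le C\nm\delta+C\eta_1\|y\|_{H^1}$. Hence $\|y\|_{H^1}\le C\nm\delta$, which yields the second estimate of proposition~\ref{propdata}.

\subsubsection{Estimation of $D\partial\gamma$}

In the first estimate, only $D\partial\gamma$ remains to be bounded. Equation (\ref{eqz}) is an elliptic system for $z$. Its coefficients are bounded in $C^1$, and its right member is bounded in $W^{1,6}$. So $z$ and $v$ are bounded in $W^{3,6}$. Therefore
\[
Dw=-(\dv v)\,\psi\,U\otimes U+v\cdot\nabla\tilde z-(\partial_jz^j)\,\bar U\otimes\bar U
\]
is bounded in $W^{2,6}$, and $D\partial_iw=\partial_iDw-\partial_iv\cdot\nabla w$ is bounded in $W^{1,6}$.

Next, by (\ref{eqpsi}), both $a^{ij}\partial_i\partial_j\gamma$ and $mS$ differ from $\sigma\delta\,U\otimes U$ by terms bounded in $W^{1,6}$. Apply (\ref{id}) to $W=\partial\gamma$, for which $\Div W=mS+Q$ and $\Curl W=0$. It shows that $D\partial_t\gamma$ is bounded in $W^{1,6}$ as well. This completes the proof of proposition~\ref{propdata}.

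\subsection{Static estimates}\label{static}

\subsubsection{Products and Jacobians}

Lebesgue's differentiation theorem gives $\|f\|_\infty\le\nphi f$. Writing $\phi=\phi_x$, we have
\[
f_1f_2-(F_1F_2)\circ\phi=f_1\,(f_2-F_2\circ\phi)+(F_2\circ\phi)\,(f_1-F_1\circ\phi),
\]
and so $\nphi{f_1f_2}\le2\nphi{f_1}\nphi{f_2}$. There is no such inequality for $\ns\cdot$ uniformly in $\ell$, because a product of fluctuations need not average out. The following substitutes will be enough.

\begin{lem}\label{lemprod}
We have
\begin{equation}\label{module}
\ns{f_1}\le C\|f_1\|_{C^r},\qquad\ns{f_1f_2}\le C\|f_1\|_{C^r}\ns{f_2}.
\end{equation}
If $\xi_1$, $\xi_2$, $\xi_3$ are smooth functions on $\RR^3$ with periodic gradients, then
\begin{equation}\label{jac}
\ns{\det(\nabla\xi_1,\nabla\xi_2,\nabla\xi_3)}\le C\,\ns{\nabla\xi_1}\ns{\nabla\xi_2}\ns{\nabla\xi_3}.
\end{equation}
\end{lem}

\begin{proof}
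The first inequality is obtained by taking $F$ constant. In the other two, only the part $|\cdot|_\ell$ needs a proof. For the product it follows from
\[
\|\Delta_j(f_1f_2)-f_1\Delta_jf_2\|_\infty\le C2^{-jr}\|f_1\|_{C^r}\|f_2\|_\infty .
\]
Now let $\xi$ have a periodic gradient. Cutting $\nabla\xi$ at the frequency $\ell^{-1/2}$, we get $\xi=\xi^0+\xi^1$, with $\xi^1$ periodic and
\begin{equation}\label{split}
\|\nabla\xi^0\|_{C^r}+\ell^{-r}\|\xi^1\|_{C^{1-r}}\le C|\nabla\xi|_\ell .
\end{equation}
Suppose that $\ns{\nabla\xi_i}=1$ for each $i$. The Jacobian of $(\xi_1^0,\xi_2^0,\xi_3^0)$ is bounded in $C^r$. What remains is a sum of three terms of the form
\[
\det(\nabla\xi^1,\nabla\xi',\nabla\xi'')=\dv\big[(\xi^1-\xi^1(x))\,\nabla\xi'\times\nabla\xi''\big],
\]
where $\nabla\xi'$ and $\nabla\xi''$ are bounded and $x$ is any fixed point. Apply $\Delta_j$, evaluate at $x$ and integrate by parts. By (\ref{split}) the result is at most $C2^j\ell^r2^{-j(1-r)}=C(2^j\ell)^r$.
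\end{proof}

\subsubsection{Regularization}

When we work near a point $x_0$, we translate it to the origin and dilate by $1/\ell$. The ball $B(x_0,\ell)$ becomes the unit ball $B_1$. The function $(\phi_{x_0}-\phi_{x_0}(x_0))/\ell$ becomes a function $\phi$ with $\phi(0)=0$, $|\nabla\phi|\ge1$ and $\|\nabla\phi\|_{C^r(B_1)}\le 2L$. We then write
\[
\nu=\nabla\phi(0),\qquad[f]=\sup_{0<R\le1}R^{-3/2-r}\|f\|_{L^2(B_R)}.
\]

\begin{lem}\label{lemreg}
Let $\delta$ be an $(\ell,L,M)$-contrast. Let $\varrho\in C_0^\infty(B_{1/2})$ be nonnegative with integral 1, and put $\delta_\tau(x)=\int\delta(x+\tau\ell z)\varrho(z)\,dz$ for $0<\tau\le\frac14$. Then
\[
\ns{\delta_\tau}\le CM,\qquad\|\delta_\tau\|_{W^{-1,6}}\le\|\delta\|_{W^{-1,6}}\le CM\ell^r .
\]
\end{lem}

\begin{proof}
Write $\Delta_j\delta(x)=\int_{\RR^3}\delta\varphi$, where $\|\varphi\|_{L^1}+2^{-j}\|\nabla\varphi\|_{L^1}\le C$. Let $E_n$ denote averaging over the dyadic cubes of side $2^{-n}$. Then
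\[
\varphi=E_j\varphi+\sum_{n>j}(E_n-E_{n-1})\varphi .
\]
The term of index $n$ is constant on cubes of side $2^{-n}$, and its $L^1$ norm is at most $C2^{j-n}$. By definition~\ref{defcontrast},
\[
\|\Delta_j\delta\|_\infty\le CM\sum_{n\ge j}2^{j-n}(2^n\ell)^r\le CM(2^j\ell)^r .
\]
This gives the bound in $W^{-1,6}$, and also $|\delta_\tau|_\ell\le CM$.

To estimate $\nphi{\delta_\tau}$ we use the dilated variables. There is an $F$ with $\sup|F|+[\delta-F\circ\phi]\le2M$. For $|x|\le\frac12$, and for $\omega$ equal to $\varrho$ or to a first derivative of $\varrho$, we claim that
\begin{equation}\label{change}
\Big|\int\big\{F(\phi(x+\tau z))-F(\phi(x)+\tau\nu\cdot z)\big\}\,\omega(z)\,dz\Big|\le CM(|x|+\tau)^r .
\end{equation}
Indeed $\phi(x+\tau z)=\phi(x)+\tau\nu\cdot z'$, where
\[
z'=z+\frac{\phi(x+\tau z)-\phi(x)-\tau\nu\cdot z}{\tau|\nu|^2}\,\nu .
\]
The map $z\mapsto z'$ is within $C(|x|+\tau)^r$ of the identity in $C^1(B_1)$. If this quantity is small, (\ref{change}) follows by a change of variables. Otherwise it is trivial.

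Let $F_\tau(s)=\int F(s+\tau\nu\cdot z)\varrho(z)\,dz$, so that $|F_\tau'|\le CM/\tau$. Put $e=\delta_\tau-F_\tau\circ\phi$. From (\ref{change}) and the bound on $[\delta-F\circ\phi]$ we obtain
\[
\|e\|_{L^2(B_R)}\le CMR^{3/2+r}\ \text{ for }\tau\le R\le1,\qquad|e|+\tau|\nabla e|\le CM\tau^r\ \text{ on }B_\tau .
\]
Hence $[e-e(0)]\le CM$. The profile $F_\tau+e(0)$ shows that $\nphi{\delta_\tau}\le CM$.
\end{proof}

\subsubsection{Estimation of a gradient by the divergence and the curl}

\begin{lem}\label{lemstatic}
Let $b=(b^{ij})$ be symmetric, uniformly positive definite and bounded in $C^\infty(\TT)$. Then every smooth field $\zeta$ on $\TT$ satisfies
\[
\ns{\nabla\zeta}\le C\big(\ns{b^{ij}\partial_i\zeta_j}+\ns{\curl\zeta}+\|\zeta\|_\infty\big).
\]
\end{lem}

\begin{proof}
We may suppose that the parenthesis is equal to 1.

\emph{Scales above $\ell$.} The operator $\zeta\mapsto(b^{ij}\partial_i\zeta_j,\curl\zeta)$ has an injective symbol. So $\nabla\zeta$ is obtained from its image by a pseudodifferential operator of order zero, up to a smoothing operator applied to $\zeta$. Operators of order zero are bounded on $C^r$ and on $C^{-r}=B^{-r}_{\infty,\infty}$. Cutting at the frequency $\ell^{-1/2}$ shows that $|f|_\ell$ is uniformly equivalent to
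\[
\inf\{\|f^0\|_{C^r}+\ell^{-r}\|f^1\|_{C^{-r}};\ f=f^0+f^1\}.
\]
Hence $|\nabla\zeta|_\ell\le C$. By (\ref{split}), the oscillation of $\zeta$ on any ball of radius $2\ell$ is at most $C\ell$.

\emph{Scales below $\ell$.} Fix $x_0$, pass to the dilated variables, and replace $\zeta$ by $(\zeta-\zeta(x_0))/\ell$. Then $\zeta$, $b^{ij}\partial_i\zeta_j$ and $\curl\zeta$ are bounded on $B_2$. The interior elliptic estimate gives $\|\nabla\zeta\|_{L^6(B_1)}\le C$.

Let $b_0=b(0)$, and let $T_{ij}$ be the Fourier multiplier $\xi_i\xi_j/b_0(\xi,\xi)$ on $\RR^3$. Every compactly supported field $w\in H^1$ satisfies
\begin{equation}\label{rep}
\partial_iw_j=T_{ij}(b_0^{kl}\partial_kw_l)+b_0^{kl}\,T_{ik}(\partial_lw_j-\partial_jw_l).
\end{equation}
Call $f$ a \emph{remainder} if $[f]\le C$. We need two facts.

The first is due to Calder\'on and Zygmund~\cite{CZ}: if $f$ is a remainder supported in $B_1$, then $T_{ij}f$ is a bounded constant plus a remainder. To see this, let $\mathsf K$ be the kernel of $T_{ij}$ away from the origin. The constant is $\int\mathsf K(-x)f(x)\,dx$, which converges absolutely, as one sees by summing over dyadic shells. Given $R$, cut $f$ at $|x|=2R$. The inner part contributes $O(R^r)$ to the constant, and its image is $O(R^{3/2+r})$ in $L^2$. The image of the outer part varies on $B_R$ by at most $CR\int_{|x|>2R}|x|^{-4}|f|\le CR^r$.

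For the second fact we compare with a flat laminate, as is done for composite media~\cite{LN}. Let $\chi\in C_0^\infty(B_1)$ be equal to 1 on $B_{1/2}$. Let $|F|\le C$, and set
\[
w=\frac{\chi\,\nu}{b_0(\nu,\nu)}\int_0^\phi F(s)\,ds .
\]
Since $|\nabla\phi-\nu|\le L|x|^r$, we have
\[
\partial_iw_j=\frac{\nu_i\nu_j}{b_0(\nu,\nu)}\,\chi\,F\circ\phi+O(|x|^r).
\]
So $b_0^{kl}\partial_kw_l-\chi\,F\circ\phi$ and $\curl w$ are remainders supported in $B_1$. By (\ref{rep}) and the first fact,
\begin{equation}\label{lam}
T_{ij}(\chi\,F\circ\phi)=\frac{\nu_i\nu_j}{b_0(\nu,\nu)}\,F\circ\phi+\text{bounded constant}+\text{remainder}.
\end{equation}

Now apply (\ref{rep}) to $w=\chi\zeta$. The terms containing $\nabla\chi$ are remainders. So is $(b-b_0)\nabla\zeta$, because its norm in $L^2(B_R)$ is at most $CR^2\|\nabla\zeta\|_{L^6(B_1)}$ and $r<\frac12$. Therefore each function to which a multiplier is applied in (\ref{rep}) has the form $\chi\,F\circ\phi$ plus a remainder supported in $B_1$. By the first fact and (\ref{lam}), each entry of $\nabla\zeta$ is a bounded function of $\phi$ plus a remainder. As $x_0$ is arbitrary, $\nphi{\nabla\zeta}\le C$.
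\end{proof}

\subsection{Dynamic estimates}\label{dynam}

We now prove lemma~\ref{lemdyn}. The point is that, in Lagrangian variables, every nonlinear term is a Jacobian with a H\"older coefficient. Put $Z=\nabla\hat p=\nabla\bar p+\nabla\zeta$, with the conventions $J_{ik}=\partial_kX^i$ and $Z_{ik}=\partial_k\hat p_i$. The letter $\mathcal F$ will stand for various smooth functions of $(\gamma,\partial\gamma,p)$. For each of them, $\|\mathcal F(\Xi)-\mathcal F(\bar\Xi)\|_{C^r}\le C\eta$.

\subsubsection{Displacement and curl}

The geodesics, parametrized by $t$, form the Hamiltonian flow of
\[
\mathcal H=\mathsf N\sqrt{1+\mathsf h^{ij}p_ip_j}-\beta^ip_i,
\]
where $\mathsf N$, $\beta$ and $\mathsf h$ are the lapse, the shift and the induced metric. Thus $v=\mathcal H_p$ and $Dp=\mathcal F$. Moreover
\begin{equation}\label{gradv}
\nabla v=\mathcal H_{pp}\nabla p+\mathcal F,
\end{equation}
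and $\mathcal H_{pp}$ is positive definite.

It follows that $\partial_tY=\mathcal H_{pp}(\Xi)Z+\mathcal F(\Xi)J$. This expression vanishes for the background, so (\ref{dyn2}) follows from (\ref{module}). At $t=0$, (\ref{gradv}) and (\ref{hyp1}) give
\begin{equation}\label{init}
\ns{\nabla\zeta(0)}\le C(\sqrt M+\eta).
\end{equation}

A Hamiltonian flow preserves $dp_i\wedge dx^i$. So $J^TZ-Z^TJ$ does not depend on $t$, and neither does $\curl\bar p$. The entries of $Y^TZ-Z^TY$ are sums of Jacobians of $X^i-x^i$, $\hat p_i$ and a coordinate function. By (\ref{jac}) and (\ref{init}),
\begin{equation}\label{estcurl}
\ns{\curl\zeta}\le C(\sqrt M+\eta)+C\ns Y(1+\ns{\nabla\zeta}).
\end{equation}

\subsubsection{Divergence}

Let $\theta=u^\alpha{}_{;\alpha}$. If $f$ is a smooth function of $(\gamma,p)$, then $Df=\mathcal F$, and $\partial f$ is affine in $\nabla p$ with coefficients $\mathcal F$. Writing $u=u^0U$, we therefore find
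\[
\theta=u^0\dv v+\mathcal F,\qquad
u^\alpha{}_{;\beta}u^\beta{}_{;\alpha}=(u^0)^2\,\partial_iv^j\partial_jv^i+\mathcal F\cdot\nabla p+\mathcal F .
\]
Now $(\dv v)^2-\partial_iv^j\partial_jv^i$ is twice the sum of the principal minors of order two of $\nabla v$. By (\ref{gradv}) and the Cauchy--Binet formula,
\begin{equation}\label{null}
\theta^2-u^\alpha{}_{;\beta}u^\beta{}_{;\alpha}=\mathcal F\cdot\mathsf m(\nabla p),
\end{equation}
where $\mathsf m(\nabla p)$ is the list of the minors of $\nabla p$ of orders 0, 1 and 2.

By the Einstein equations, Raychaudhuri's identity reads
\[
u^0D\theta=-u^\alpha{}_{;\beta}u^\beta{}_{;\alpha}-\rho/2+\Lambda .
\]
Put $\Theta=\hat\theta\det J$. We have $\partial_t\det J=\widehat{\dv v}\,\det J$ and $\hat m\det J=m(0)$. Hence, with $b=u^0\mathcal H_{pp}$,
\begin{align}
\Theta&=\tr\big(b(\Xi)\,Z\adj J\big)+\mathcal F(\Xi)\det J,\label{Theta1}\\
\partial_t\Theta&=\mathcal F(\Xi)\cdot\mathsf M+\mathcal F(\Xi)\,m(0),\label{Theta2}
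\end{align}
where $\mathsf M=\mathsf m(\widehat{\nabla p})\det J$. By the chain rule, each entry of $\mathsf M$ is, up to sign, the Jacobian of three of the functions $X^i$ and $\hat p_i$, at most two of which are components of $\hat p$. The entries of $Z\adj J$ are Jacobians with exactly one component of $\hat p$.

Expand these Jacobians by multilinearity, and use (\ref{jac}) and $\ns Y\le1$. This gives
\begin{gather*}
\ns{\mathsf M-\bar{\mathsf M}}\le Ch(1+h),\\
\ns{Z\adj J-Z}+\ns{\det J-1}\le C\ns Y(1+\ns{\nabla\zeta}).
\end{gather*}
Subtract from (\ref{Theta1}) and (\ref{Theta2}) the same identities for the background. By (\ref{module}) and (\ref{hyp1}),
\begin{gather*}
\ns{\Theta-\bar\Theta-\bar b^{ij}\partial_i\zeta_j}\le C(\ns Y+\eta)(1+\ns{\nabla\zeta}),\\
\ns{\partial_t(\Theta-\bar\Theta)}\le C\big(h(1+h)+\eta+M\big).
\end{gather*}
Together with (\ref{init}), (\ref{estcurl}), the bound $\|\zeta\|_\infty\le\eta$ and lemma~\ref{lemstatic}, these inequalities yield
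\[
\ns{\nabla\zeta}\le C(\sqrt M+\eta+Mt)+C\int_0^th(1+h)\,ds+C(\ns Y+\eta)(1+\ns{\nabla\zeta}).
\]
If $c_0$ is small, the left member absorbs the term $C(\ns Y+\eta)\ns{\nabla\zeta}$. Since $Y(0)=0$, (\ref{dyn2}) gives $\ns Y\le C\int_0^t(h+\eta)\,ds$. This proves (\ref{dyn1}).

\section{Stability results}\label{stab}

In this section the density is merely bounded, and the constraints play no role.

\subsection{Linear estimates}\label{linear}

Suppose that $|\gamma-\bar\gamma|+|v|\le\eta_0$, and that $\partial\gamma$ and $\partial v$ are bounded. Constants may depend on these bounds. For a covector field $W$ with $W,\partial W\in L^\infty_tL^2$, put
\[
j^\alpha=\tfrac12U^\alpha\gamma^{\mu\nu}W_\mu W_\nu-\gamma^{\alpha\mu}W_\mu\,U^\nu W_\nu .
\]
Since $U$ is timelike and the slices are spacelike, $j^0$ is comparable to $|W|^2$. A direct computation gives
\begin{equation}\label{current}
\partial_\alpha j^\alpha=-U^\nu W_\nu\,\Div W+O\big(|W|\,|\Curl W|+|W|^2\big).
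\end{equation}
Hence we have the energy estimate
\begin{equation}\label{energy}
\|W(t)\|_2\le C\|W(0)\|_2+C\int_0^t\big(\|\Div W\|_2+\|\Curl W\|_2\big)\,ds .
\end{equation}

On the other hand, (\ref{id}) and the spatial part of $\Curl W$ form an elliptic system for $(W_1,W_2,W_3)$ on each slice, with Lipschitz coefficients. All the other derivatives of $W$ are determined algebraically by the $\partial_iW_j$, $DW$ and $\Curl W$. So for $1<q<\infty$,
\begin{equation}\label{elliptic}
\|\partial W\|_q\le C\big(\|DW\|_q+\|\Div W\|_q+\|\Curl W\|_q+\|W\|_q\big).
\end{equation}

The next lemma says that a source which is carried by the matter only needs to be measured in $H^{-1}$.

\begin{lem}\label{lemwave}
Let $\mu\in L^\infty_tL^2$ satisfy $\partial_t\mu+\dv(\mu v)=f_1$, with $f_1\in L^\infty_tH^{-1}$. Then
\begin{equation}\label{transport}
\nm{\mu(t)}\le C\nm{\mu(0)}+C\int_0^t\nm{f_1}\,ds .
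\end{equation}
Suppose moreover that $\gamma^{\alpha\beta}\partial_\alpha\partial_\beta w=\mu+f_2$, with $w,\partial w,\partial^2w\in L^\infty_tL^2$. Then $\|(w,\partial w)(t)\|_2\le C\mathcal R(t)$, where
\[
\mathcal R(t)=\|(w,\partial w)(0)\|_2+\nm{\mu(0)}+\int_0^t\big(\nm{f_1}+\|f_2\|_2\big)\,ds .
\]
The same holds if $\gamma^{\alpha\beta}$ is replaced by $\gamma^{\alpha\beta}/|\gamma^{00}|$.
\end{lem}

\begin{proof}
If $\varphi,\partial\varphi\in L^\infty_tL^2$, then
\begin{equation}\label{dual}
\int_0^t\!\!\int\mu\,D\varphi=\Big[\int\mu\varphi\Big]_0^t-\int_0^t\langle f_1,\varphi\rangle\,ds .
\end{equation}
Take first $D\varphi=0$, with $\varphi(t)$ smooth and arbitrary. The flow is bi-Lipschitzian, so the norms $\|\varphi(s)\|_{H^1}$ are comparable to each other. This gives (\ref{transport}).

Next let $e(t)=\sup_{s\le t}\|(w,\partial w)(s)\|_2$, and integrate (\ref{current}) with $W=\partial w$. The only term which needs attention is $\int_0^t\int\mu\,Dw$. By (\ref{dual}) with $\varphi=w$, and by (\ref{transport}), it is at most $C\mathcal Re$ in absolute value. So
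\[
e^2\le C\mathcal R^2+C\mathcal Re+C\int_0^te^2\,ds,
\]
and we conclude by Gronwall's lemma. Dividing $\gamma$ by $|\gamma^{00}|$ changes nothing in the argument.
\end{proof}

\subsection{Distance between two solutions}

We prove theorem~\ref{thm2}. By (\ref{R}), $DS=S_1(\gamma,\partial\gamma,v)$ for a smooth function $S_1$. Hence
\begin{equation}\label{mS}
\partial_t(mS)+\dv(mS\,v)=mS_1 .
\end{equation}
Primes refer to the second solution. We apply lemma~\ref{lemwave} to $w=\gamma-\gamma'$ and $\mu=mS-m'S'$, with
\begin{align*}
f_1&=(m-m')S_1+m'(S_1-S_1')-\dv\big(m'S'(v-v')\big),\\
f_2&=Q-Q'-w^{\alpha\beta}\partial_\alpha\partial_\beta\gamma' .
\end{align*}
The functions $S$ and $S_1$ are bounded in $W^{1,6}$. They are therefore multipliers of $H^1$, and so of $H^{-1}$. It follows that $\nm{f_1}\le Cd$ and $\nm{\mu(0)}\le Cd(0)$. Since $\|w\,\partial^2\gamma'\|_2\le\|w\|_3\|\partial^2\gamma'\|_6$, we also have $\|f_2\|_2\le Cd$.

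The other differences obey
\begin{gather*}
\partial_t(m-m')+\dv\big((m-m')v\big)=-\dv\big(m'(v-v')\big),\\
D(v-v')=V-V'-(v-v')\cdot\nabla v' .
\end{gather*}
We estimate the first by (\ref{transport}), and the second in $L^2$. Altogether $d(t)\le Cd(0)+C\int_0^td\,ds$, which proves theorem~\ref{thm2}.

\subsection{Regularity of the metric}

We turn to theorem~\ref{thm3}, and write $G=\partial\gamma$. If $\epsilon$ is small, (\ref{interp}) shows that
\begin{equation}\label{near}
|\gamma-\bar\gamma|+|G-\bar G|+|v|<\eta_0
\end{equation}
at $t=0$. We work on the largest interval $[0,T_1[\,\subset[0,T[$ on which (\ref{near}) holds. There $m$ and $\partial v$ are bounded, by (\ref{R}). Constants depend only on $A$.

\subsubsection{Estimation of $\partial^2\gamma$ in $L^6$}

We have $\Div G=mS+Q$ and $\Curl G=0$. So (\ref{elliptic}) gives
\begin{equation}\label{ell0}
\|\partial G\|_q\le C(1+\|DG\|_q),\qquad q=2,4,6 .
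\end{equation}
From the identity $\partial Df=D\partial f+\partial v\cdot\nabla f$ we get
\[
(\Div,\Curl)\,DW=D\,(\Div,\Curl)\,W+\mathcal C\,\partial W,
\]
where the coefficients $\mathcal C$ are linear combinations of $D\gamma$, $\gamma\,\partial v$ and $\partial v$. They are bounded. Moreover $D\partial v=\partial V-\partial v\cdot\nabla v$ and $Dm=-m\dv v$. Hence $Dm$ is bounded, and
\[
|D\mathcal C|+|D^2m|\le C(1+|\partial G|).
\]
Commuting once, and then twice, we obtain
\begin{align}
|\Div DG|+|\Curl DG|&\le C(1+|\partial G|),\label{com1}\\
|\Div D^2G|+|\Curl D^2G|&\le C(1+|\partial G|^2+|\partial DG|).\label{com2}
\end{align}

By (\ref{energy}), (\ref{ell0}), (\ref{com1}) and Gronwall's lemma, $\|DG\|_2+\|\partial G\|_2\le C$. Let
\[
e(t)=1+\sup_{s\le t}\|D^2G(s)\|_2 .
\]
The derivative $\partial_tDG$ is determined algebraically by $\nabla DG$, $\Div DG$ and $\Curl DG$. So the hypothesis on the data gives $e(0)\le C$. From (\ref{elliptic}) with $W=DG$, Sobolev's inequality and (\ref{ell0}), we get
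\begin{equation}\label{ell1}
\|\partial DG\|_2+\|DG\|_6+\|\partial G\|_6\le Ce .
\end{equation}
Then (\ref{energy}), (\ref{com2}) and (\ref{ell0}) yield
\begin{equation}\label{en2}
e(t)^2\le C+C\int_0^te^2\,ds+CI(t),\qquad I(t)=\int_0^t\|DG\|_4^4\,ds .
\end{equation}

To estimate $I$, let $f$ be a component of $G$ along a trajectory. It is bounded, and
\[
\int_0^t(f')^4\,ds=\big[f(f')^3\big]_0^t-3\int_0^tf(f')^2f''\,ds .
\]
We integrate over all the trajectories. The Jacobian of the flow is bounded above and below, and
\[
\|DG\|_3^3\le\|DG\|_2^{3/2}\|DG\|_6^{3/2}\le Ce^{3/2}.
\]
Therefore $I\le Ce^{3/2}+CI^{1/2}(\int_0^te^2)^{1/2}$, and so $I\le Ce^{3/2}+C\int_0^te^2$. We insert this in (\ref{en2}). Young's inequality and Gronwall's lemma give $e\le C$.

By (\ref{ell1}), the solution is a strong solution of size $C$, and $\|DG\|_{H^1}\le C$. Theorem~\ref{thm2} now gives $d(t)\le Cd(0)$. By (\ref{interp}), the left member of (\ref{near}) is at most $C\epsilon^{1/4}$. For small $\epsilon$ this forces $T_1=T$.

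\subsubsection{Higher derivatives}

It remains to show that the solution is bounded in $C^\infty$ on $[0,T[$. These bounds need not be uniform with respect to the data. For an integer $s\ge2$, let
\[
N_s=1+\|G\|_{H^s}+\|v\|_{H^s}+\|m\|_{H^{s-1}} .
\]
Divide the first equation of (\ref{R}) by $|\gamma^{00}|$, and write it as
\[
\tilde\gamma^{\alpha\beta}\partial_\alpha\partial_\beta\gamma=m\tilde S+\tilde Q,\qquad\tilde\gamma^{00}=-1 .
\]
Identity (\ref{mS}) holds for $\tilde S$, with some smooth $\tilde S_1$. For $1\le n\le s$, we apply lemma~\ref{lemwave} to $w=\nabla^n\gamma$ and $\mu=\nabla^n(m\tilde S)$. Here
\[
f_1=\nabla^n(m\tilde S_1)-\dv\big([\nabla^n,v]\,m\tilde S\big),\qquad
f_2=\nabla^n\tilde Q-[\nabla^n,\tilde\gamma^{\alpha\beta}]\,\partial_\alpha\partial_\beta\gamma .
\]
The first commutator consists of products of derivatives of $\nabla v$ and $m\tilde S$, of total order $n-1$. Since $\tilde\gamma^{00}$ is constant, the second consists of products of spatial derivatives of $\nabla\tilde\gamma$ and $G$, of total order $n$. These four functions are bounded, so Moser's inequalities give $\nm{f_1}+\|f_2\|_2\le C_sN_s$.

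In the same way, (\ref{transport}) applies to $\nabla^nm$. The usual transport estimate gives $\frac d{dt}\|v\|_{H^s}\le C_sN_s$. Hence
\[
N_s(t)\le C_sN_s(0)+C_s\int_0^tN_s\,dt' .
\]
Every $N_s$ is thus bounded on $[0,T[$, and the equations bound the time derivatives. This completes the proof of theorem~\ref{thm3}.

\section{Application to universes made of many bodies}\label{appl}

Fix $L_0\ge1$. Call \emph{body} any function $f\,{\bf 1}_{\{\varphi>0\}}$ on the unit cube, with integral 1, such that
\[
f\ge0,\qquad\|f\|_{C^r}+\|\varphi\|_{C^{1+r}}\le L_0,\qquad|\varphi|+|\nabla\varphi|\ge1/L_0,
\]
and such that $\{\varphi>0\}$ is at a distance at least $1/L_0$ from the faces. Cut $\TT$ into $n^3$ equal cubic cells. In each cell let $1+\delta_n$ be a rescaled body, \emph{chosen freely and independently of the other cells}.

Then $\delta_n$ is an $(\ell,L,M)$-contrast with $\ell=c_1/n$, where $c_1$, $L$ and $M$ depend only on $L_0$. Indeed, if $c_1$ is small, a ball $B(x,\ell)$ which meets the surface of a body lies in one cell, and $|\nabla\varphi|\ge1/(2L_0)$ on it. We take for $\phi_x$ a multiple of the rescaled $\varphi$, and for $F$ a step function. On the other balls we take $\phi_x$ linear and $F$ constant. Moreover $\delta_n$ has mean zero on each cell. So its mean over a cube of side $R$ is $O(\min(1,\ell/R))$, and Poincar\'e's inequality gives $\nm{\delta_n}\le C/n$.

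For large $n$, theorem~\ref{thm1} therefore provides an exact space-time containing these $n^3$ bodies, with vacuum between them. Its time of existence does not depend on $n$, and its distance to the background is $O(1/n)$. The bodies stay separated, since they are carried by a bi-Lipschitzian flow. The next statement applies to these solutions in particular.

\begin{cor}
Let $\delta_n$ be $(\ell_n,L,M)$-contrasts with $\ell_n\to0$, and let $(g_n,\rho_n,u_n)$ be the solutions given by theorem~\ref{thm1}. Then $g_n\to\bar g$ in $C^1([0,T]\times\TT)$, and $u_n\to\bar u$ uniformly. Moreover, for every $t\in[0,T]$:
\begin{enumerate}
\item the functions $\rho$, $\theta$ and $\theta^2-u^\alpha{}_{;\beta}u^\beta{}_{;\alpha}$ converge weakly-$*$ in $L^\infty$ to their background values;
\item all the components of $\gamma_n-\bar\gamma$ other than $\gamma_n^{00}-\bar\gamma^{00}$ tend to zero in $H^2$, and
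\[
\bar\gamma^{ij}\partial_i\partial_j(\gamma_n^{00}-\bar\gamma^{00})-\bar k\,(m_n-\bar m)\longrightarrow0\quad\text{in }L^2 .
\]
\end{enumerate}
\end{cor}

\begin{proof}
The convergence of $g_n$, $u_n$ and $\rho_n$ follows from theorem~\ref{thm1} and (\ref{interp}). The fields $p_n$ are uniformly Lipschitzian and converge uniformly. So the minors of $\nabla p_n$ converge weakly-$*$ to those of $\nabla\bar p$. Since $\theta$ is affine in $\nabla p$, the first assertion follows from (\ref{null}).

By (\ref{id}) and the bound on $D\partial\gamma$ in proposition~\ref{propmain}, the function $a^{ij}\partial_i\partial_j\gamma-mS$ is bounded in $H^1$ at each time. This bound survives the limit $\tau\to0$, and it is uniform in $n$. The function converges weakly to its background value, hence strongly in $L^2$. As $a_n$ and $S_n$ converge uniformly, we get
\[
\bar\gamma^{ij}\partial_i\partial_j(\gamma_n-\bar\gamma)-(m_n-\bar m)\,\bar k\,\bar U\otimes\bar U\longrightarrow0\quad\text{in }L^2 .
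\]
Since $\bar U=(1,0)$, the second assertion follows by elliptic regularity.
\end{proof}

So every background is the limit of clumpy dust space-times for which the effective stress-energy tensor of~\cite{GW1} is zero. Buchert's term,
\[
\mathcal Q_{\mathcal D}=\big\langle\theta^2-u^\alpha{}_{;\beta}u^\beta{}_{;\alpha}\big\rangle_{\mathcal D}-\tfrac23\langle\theta\rangle_{\mathcal D}^2,
\]
formed with volume averages over a fixed domain $\mathcal D$ of one of our slices, tends to its background value. That value is zero for a Friedmann universe. Finally, the second assertion says that the fluctuations of the metric are described, to leading order, by a single potential which obeys Poisson's equation.

\renewcommand{\refname}{\centerline{\normalsize\bf REFERENCES}}
\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} \textbf{40} (1987), 803--847.

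\bibitem{BL} J.-P.~Bruneton and J.~Larena, Dynamics of a lattice Universe, arXiv:1204.3433.

\bibitem{Bu} T.~Buchert, On average properties of inhomogeneous fluids in general relativity: dust cosmologies, \emph{Gen. Relativity Gravitation} \textbf{32} (2000), 105--125.

\bibitem{B11} T.~Buchert et al., Is there proof that backreaction of inhomogeneities is irrelevant in cosmology?, \emph{Classical Quantum Gravity} \textbf{32} (2015), 215021.

\bibitem{BE} T.~Buchert and J.~Ehlers, Averaging inhomogeneous Newtonian cosmologies, \emph{Astron. Astrophys.} \textbf{320} (1997), 1--7.

\bibitem{CZ} A.~P.~Calder\'on and A.~Zygmund, Local properties of solutions of elliptic partial differential equations, \emph{Studia Math.} \textbf{20} (1961), 171--225.

\bibitem{Ch} J.-Y.~Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{26} (1993), 517--542.

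\bibitem{CBF} Y.~Choquet-Bruhat and H.~Friedrich, Motion of isolated bodies, \emph{Classical Quantum Gravity} \textbf{23} (2006), 5941--5949.

\bibitem{CS} T.~Clifton and R.~A.~Sussman, Cosmological backreaction in spherical and plane symmetric dust-filled space-times, arXiv:1904.02557.

\bibitem{Du} A.~Dutrifoy, On 3-D vortex patches in bounded domains, \emph{Comm. Partial Differential Equations} \textbf{28} (2003), 1237--1263.

\bibitem{ES} A.~Einstein and E.~G.~Straus, The influence of the expansion of space on the gravitation fields surrounding the individual stars, \emph{Rev. Modern Phys.} \textbf{17} (1945), 120--124.

\bibitem{Ellis} G.~F.~R.~Ellis, Relativistic cosmology: its nature, aims and problems, in \emph{General Relativity and Gravitation}, Reidel, Dordrecht, 1984, 215--288.

\bibitem{FB} Y.~Four\`es-Bruhat, Th\'eor\`emes d'existence en m\'ecanique des fluides relativistes, \emph{Bull. Soc. Math. France} \textbf{86} (1958), 155--175.

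\bibitem{GSR} P.~Gamblin and X.~Saint Raymond, On three-dimensional vortex patches, \emph{Bull. Soc. Math. France} \textbf{123} (1995), 375--424.

\bibitem{GW1} S.~R.~Green and R.~M.~Wald, A new framework for analyzing the effects of small scale inhomogeneities in cosmology, \emph{Phys. Rev. D} \textbf{83} (2011), 084020.

\bibitem{GW2} S.~R.~Green and R.~M.~Wald, Examples of backreaction of small scale inhomogeneities in cosmology, \emph{Phys. Rev. D} \textbf{87} (2013), 124037.

\bibitem{HS} M.~Had\v zi\'c and J.~Speck, The global future stability of the FLRW solutions to the dust-Einstein system with a positive cosmological constant, \emph{J. Hyperbolic Differ. Equ.} \textbf{12} (2015), 87--188.

\bibitem{Ko} M.~Korzy\'nski, Backreaction and continuum limit in a closed universe filled with black holes, arXiv:1312.0494.

\bibitem{LN} Y.~Y.~Li and L.~Nirenberg, Estimates for elliptic systems from composite material, \emph{Comm. Pure Appl. Math.} \textbf{56} (2003), 892--925.

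\bibitem{LW} R.~W.~Lindquist and J.~A.~Wheeler, Dynamics of a lattice universe by the Schwarzschild-cell method, \emph{Rev. Modern Phys.} \textbf{29} (1957), 432--443.

\bibitem{LO} C.~Liu and T.~A.~Oliynyk, Cosmological Newtonian limits on large spacetime scales, \emph{Comm. Math. Phys.} \textbf{364} (2018), 1195--1304.

\bibitem{O1} T.~A.~Oliynyk, A rigorous formulation of the cosmological Newtonian limit without averaging, arXiv:0908.4454.

\bibitem{O2} T.~A.~Oliynyk, The Newtonian limit on cosmological scales, \emph{Comm. Math. Phys.} \textbf{339} (2015), 455--512.

\bibitem{SG} S.~Sikora and K.~G\l\'od, Example of an inhomogeneous cosmological model in the context of backreaction, arXiv:1612.03604.

\end{thebibliography}

\end{document}
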